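# Fluctuations of the range of tree-indexed random walk in all dimensions d ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_n$ be the number of sites of $\mathbb Z^d$ visited by a random walk indexed by a uniform plane tree with $n$ edges. We find the asymptotic variance and the limit law of $R_n-\mathbb ER_n$ for every $d\ge4$. The fluctuations are Gaussian of order $\sqrt n$ for $d\ge7$, and Gaussian of order $\sqrt{n\log n}$ for $d=6$. For $d=5$ and $d=4$ they have orders $n^{3/4}$ and $n/\log^2n$, and the limit is a non-Gaussian renormalised self-intersection local time of integrated super-Brownian excursion. We also prove, for all $d\geq7$, two conjectures of Bai and Hu on the walk indexed by the infinite tree.

## 1. Introduction

Let $\theta$ be a symmetric probability on $\mathbb Z^d$ whose support is finite and generates $\mathbb Z^d$. Let $\Gamma$ be its covariance matrix. Let $T_n$ be a uniform rooted plane tree with $n$ edges, that is, a critical geometric Galton–Watson tree conditioned on its size. Put independent $\theta$-steps on the edges, and let $V_v$ be the sum of the steps from the root to $v$. Set
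$$\mathcal R_n=\{V_v:v\in T_n\},\qquad R_n=|\mathcal R_n|,\qquad a_n=\mathbb ER_n .$$

### Previous results

Le Gall and Lin [9, Theorem 1 and Section 3] proved that
$$\frac{R_n}n\to c>0\ \text{ in probability }(d\ge5),\qquad \frac{\log n}{n}R_n\to8\pi^2\sqrt{\det\Gamma}\ \text{ in }L^2\ (d=4).\tag{1.1}$$
For $d\le3$, they showed that $n^{-d/4}R_n$ already has a random limit [10]. For ordinary random walk, the fluctuations of the range were found by Jain and Pruitt [5] and Le Gall [8]. The corresponding question for $R_n$ in $d\geq4$ is posed by Bai and Hu [4]. To my knowledge it was open in every such dimension.

The best known result concerns an infinite tree. Take a half-line, the spine, and attach to each of its vertices two independent critical geometric Galton–Watson trees, one on each side. Let $(V(j))_{j\in\mathbb Z}$ be the positions read along the contour, with time $0$ at the end of the spine. This process has stationary increments, and the contour height $(\mathsf C_j)$ is a two-sided simple random walk [4]. Put
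$$\widetilde R_n=|V[0,n]|,\qquad Y_n=|V[0,n]\setminus V(-\infty,0]| .$$
For simple random walk steps, Bai and Hu [4] proved that $Y_n$ has linear variance for $d>8$ and satisfies a central limit theorem for $d>16$. They made two conjectures:

- The variance of $Y_n$ is linear for all $d\ge7$.
- In high dimensions $\operatorname{Var}(\widetilde R_n)/n$ has a positive limit different from that of $\operatorname{Var}(Y_n)/n$, and $\widetilde R_n$ has no Gaussian limit.

### New results

Let $\mathcal I$ be integrated super-Brownian excursion, normalised as the occupation measure of the Brownian snake with lifetime $\sqrt2$ times the standard Brownian excursion. By [1, 6],
$$\mathcal I_n:=\frac1{n+1}\sum_{v\in T_n}\delta_{n^{-1/4}\Gamma^{-1/2}V_v}\Longrightarrow\mathcal I .\tag{1.2}$$
Let $\varphi_\varepsilon$ be the $\mathcal N(0,\varepsilon\,\mathrm{Id})$ density. Let $\gamma^\varepsilon$ be $\iint\varphi_\varepsilon(x-y)\mathcal I(dx)\mathcal I(dy)$ minus its mean.

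**Theorem 1.**

**(a)** For $d=4,5$, the limit $\gamma_d=\lim_{\varepsilon\to0}\gamma^\varepsilon$ exists in $L^2$, and is neither constant nor Gaussian. With convergence of variances,
$$\frac{\log^2n}{n}(R_n-a_n)\Longrightarrow-32\pi^4\sqrt{\det\Gamma}\;\gamma_4\qquad(d=4),$$
$$\frac{R_n-a_n}{n^{3/4}}\Longrightarrow-\frac{c^2}{2\sqrt{\det\Gamma}}\;\gamma_5\qquad(d=5).$$

**(b)** For $d=6$, $\ \operatorname{Var}R_n\sim\dfrac{c^4}{32\pi^6\det\Gamma}\,n\log n$.

**(c)** For $d\ge7$, $\ \operatorname{Var}R_n=\kappa n+O(n^{3/4})$ for some $\kappa>0$.

**(d)** For $d\ge6$, $\ (R_n-a_n)/\sqrt{\operatorname{Var}R_n}\Longrightarrow\mathcal N(0,1)$.

**Theorem 2.** Let $d\ge7$. Let $B$ be a standard linear Brownian motion and $Z$ an independent standard Gaussian variable. There is $\beta>0$ such that, with convergence of second moments,
$$\Big(\frac{Y_n-cn/2}{\sqrt n},\frac{\widetilde R_n-cn/2}{\sqrt n}\Big)\Longrightarrow\Big(\sqrt{\tfrac\kappa2}Z+\beta B_1,\ \sqrt{\tfrac\kappa2}Z+\beta\big(B_1-2\min_{[0,1]}B\big)\Big).$$

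Thus $Y_n$ satisfies a central limit theorem for all $d\geq 7$, with variance $\kappa/2+\beta^2$. By Pitman's theorem, $B_1-2\min B$ has the $\chi_3$ law. So the second limit has variance $\kappa/2+(3-8/\pi)\beta^2$, and it is not Gaussian by Cramér's decomposition theorem. This proves both conjectures.

### Method

We use the strategy that Asselah, Schapira and Sousi [3], building on Le Gall [8], developed for the capacity of the range in $\mathbb Z^4$. They split the object into independent copies of itself and a cross term. They then localise the escape events in the cross term, which turns it into a constant times an interaction of occupation measures.

Cutting a tree-indexed walk at a fixed time does not give independent pieces. We cut instead at a random branch point, using an exact discrete form of Aldous's recursive self-similarity [2]. The resulting recursion is analysed in the style of the quicksort recurrence. Rosen [11] found analogous dimension thresholds for self-intersections of super-Brownian motion. As in [4], only geometric offspring is treated.

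Besides (1.1), (1.2) and textbook results, we use two classical facts. First, the mean height of $T_n$ is $O(\sqrt n)$. Second, $p_h=\theta^{*h}$ satisfies the local limit theorem [7, Chapter 2]: $p_h(x)$ equals the $\mathcal N(0,h\Gamma)$ density up to an error $O(h^{-d/2-1})$. In the bipartite case the density is doubled on one parity class, and $p_h$ vanishes on the other.

We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm and $\langle f,g\rangle=\sum_xf(x)g(x)$.

## 2. Cutting the tree into three pieces

The contour of $T_n$ runs over the times $0,\dots,2n$, and the times $0,\dots,2n-1$ index its corners. Since $\theta$ is symmetric, the law of the spatial tree is invariant under re-rooting at a fixed contour time, followed by recentring. Put
$$\ell_n(x)=\#\{v:V_v=x\},\qquad D_n(x)=\sum_{v:V_v=x}\deg v .$$
Thus $D_n$ counts corners, and $\mathbf 1_{\mathcal R_n}\le\ell_n\le D_n$ for $n\ge1$.

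The number of ordered forests of $j$ plane trees with $m$ edges in total is
$$\frac{j}{2m+j}\binom{2m+j}{m}.\tag{2.1}$$
Set
$$u_n=4^{-n}\binom{2n}n,\qquad\rho_n(h)=\binom{2n}{n-h}\Big/\binom{2n}n=\prod_{i=1}^h\frac{n-i+1}{n+i}\le e^{-h^2/2n}.$$

Fix a plane tree with $H\ge1$ edges. The expected number of its embeddings in $T_n$, preserving the cyclic order at each vertex, is
$$2(n+1)H\rho_n(H).\tag{2.2}$$
To see this, graft a tree in each of its $2H$ corners, choose one of $2n$ root corners, and use (2.1). Similarly, a uniform vertex of $T_n$ has height $h$ with probability
$$\pi_n(h)=\frac{2h+1}{n+h+1}\rho_n(h)=\rho_n(h)-\rho_n(h+1).\tag{2.3}$$

Now choose $(s,t)$ uniformly with $0\le s\le t\le2n$. Attach three dangling half-edges, called legs, at the contour times $0,s,t$, in this order. The paths between the legs meet at a single vertex $o$. Let $e_1,e_2,e_3$ be the edges or legs at $o$ leading to the three legs.

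Split $o$ into three vertices. The $i$-th keeps $e_i$ and the edges lying strictly between $e_i$ and $e_{i+1}$ in cyclic order, where $e_4=e_1$. This gives plane trees $T^1,T^2,T^3$, each rooted at its leg and marked at its copy of $o$. Let $N_i$ be their numbers of edges, so that $\sum N_i=n$.

**Lemma 3.** Given $(N_1,N_2,N_3)$, the three spatial trees are independent, and $T^i$ is a copy of $T_{N_i}$ with a uniform marked vertex. Moreover,
$$\mathbb P(N_i=n_i,\ i=1,2,3)=\frac{u_{n_1}u_{n_2}u_{n_3}}{(2n+1)u_n},\qquad\mathbb P(N_1=k)=\frac{u_k}{(2n+1)u_n}.\tag{2.4}$$

*Proof.* The construction is a bijection onto triples of rooted plane trees with a marked vertex and $n$ edges in total. To invert it, list the edges at each marked vertex starting from the one leading to the leg, and concatenate the three lists.

There are $\binom{2k}k$ marked rooted trees with $k$ edges, and $(2n+1)\binom{2n}n$ triples $(T,s,t)$. Also $\sum_{i+j=m}u_iu_j=1$. This gives (2.4). The steps are independent, and their law does not depend on the orientation of the edges. ∎

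By (2.4), $(N_i/n)_i$ converges to the Dirichlet$(\frac12,\frac12,\frac12)$ law, so $\mathbb E\sum_i(N_i/n)^a\to3/(2a+1)$. We obtain
$$\lambda_a:=\sup_{n\ge2}\mathbb E\sum_i(N_i/n)^a<1\quad(a>1),\qquad\mathbb E(N_1+1)^{-1/4}\lesssim(n+1)^{-1/4}.\tag{2.5}$$

Write $\mathcal R^i$ and $\ell^i$ for the ranges and occupation functions of the pieces, with $o$ placed at the origin. Then
$$R_n=\sum_i|\mathcal R^i|-\chi_n,\qquad\chi_n=\sum_{i<j}|\mathcal R^i\cap\mathcal R^j|-|\mathcal R^1\cap\mathcal R^2\cap\mathcal R^3|\ \geq 0.\tag{2.6}$$

**Gluing at roots.** In a tree with $k\ge1$ edges, a uniform corner selects each vertex with probability at least $1/(2k)$. By re-rooting invariance, we may therefore bound nonnegative functionals of $(\ell^1,\ell^2,\ell^3)$ as if the pieces were glued at their roots. This costs a factor $8$ in expectation, and we use it without further comment.

## 3. The recursion

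Suppose that $x_n=3\mathbb Ex_{N_1}+t_n$ for all $n\ge0$. Then $x_0=-t_0/2$, and
$$x_n=t_n+n\Big(x_1-t_1+\frac32\sum_{k=2}^n\frac{t_k}{k(k-1)}\Big),\qquad n\ge1.\tag{3.1}$$
Indeed, $y_n=x_n-t_n$ satisfies $(2n+1)u_ny_n=3\sum_{k\le n}u_kx_k$. Subtracting consecutive identities and using $(2n-1)u_{n-1}=2nu_n$ gives $(2n-2)y_n-2ny_{n-1}=3t_n$. This telescopes after division by $2n(n-1)$.

Let $F$ be a real functional of spatial trees, invariant under re-rooting and translation. Define
$$\tau_n=F(T_n)-\sum_iF(T^i),\qquad X_n=F(T_n)-\mathbb EF(T_n),\qquad W_n=X_n-\sum_iX^i,$$
where $X^i=F(T^i)-\mathbb E[F(T^i)\mid N_i]$. Given the sizes, the $X^i$ are independent and centred. We call $\tau_n$ the *toll*.

**Lemma 4.**

(i) $|W_n-\tau_n|\le C\max_{k\le n}|\mathbb E\tau_k|$, with $C$ an absolute constant.

(ii) If $a>1/2$ and $\|\tau_k\|_2\le M(k\vee1)^a$ for all $k\le n$, then $\|X_n\|_2\le C_a(M+\|X_1\|_2)n^a$.

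(iii) If $\|\tau_n\|_2=O(n^a)$ with $0<a<1/2$, then $\operatorname{Var}F(T_n)=\kappa_Fn+O(n^{1/2+a})$ for some $\kappa_F\ge0$.

*Proof.* (i) With $x_n=\mathbb EF(T_n)$, we have $W_n-\tau_n=\sum_ix_{N_i}-x_n$. Apply (3.1) with $t_n=\mathbb E\tau_n$, using $\sum N_i=n$ and $N\sum_{k>N}1/(k(k-1))=1$ for $N\geq1$.

(ii) We have $X_0=0$ and
$$\|X_k\|_2\le\Big(\mathbb E\sum_iv_{N_i}\Big)^{1/2}+\|W_k\|_2,\qquad\text{where }v_j=\|X_j\|_2^2.$$
Let $m=\max_{1\le k\le n}k^{-a}\|X_k\|_2$. Either the maximum is attained at $k=1$, or $m\le\lambda_{2a}^{1/2}m+CM$.

(iii) We have $v_n=3\mathbb Ev_{N_1}+t_n$ with $t_n=2\mathbb E[X_nW_n]-\mathbb EW_n^2$. Using (ii) with an exponent slightly above $1/2$ gives $t_n=O(n^{1-\delta})$ for some $\delta>0$. So $v_n=O(n)$ by (3.1). Hence $t_n=O(n^{1/2+a})$, and (3.1) concludes the proof. ∎

## 4. Moments of the cross terms

Let $m_n^{(p)}(x_1,\dots,x_p)=\mathbb E\prod_iD_n(x_i)$.

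**Lemma 5.** For an integer $p\ge1$ and conjugate exponents $\sigma\in(1,2]$ and $\sigma'$,
$$\|m^{(p)}_n\|_{\ell^{\sigma'}}\le C_{p,\sigma}\Big(\int_{[-\pi,\pi]^d}(n^{-1/2}+|\xi|^2)^{-2\sigma}d\xi\Big)^{p/\sigma}.$$

*Proof.* Put legs at the root and at $p$ ordered contour times. The subtree they span arises from one of finitely many trivalent plane shapes with $p+1$ leaves, by giving each of the $2p-1$ edges $e$ a length $h_e\ge0$. Let $H=\sum h_e$.

The rest of the tree is a forest of $2H+p+1$ trees with $n-H$ edges. By (2.1), the expected number of ordered $p$-tuples with given shape and lengths is therefore at most
$$C_p(H+1)e^{-H/\sqrt n}\le C_p\sum_{e_*}(h_{e_*}+1)\prod_ee^{-h_e/\sqrt n}.$$

Put $g=\sum_he^{-h/\sqrt n}p_h$. Then $g*g=\sum_h(h+1)e^{-h/\sqrt n}p_h$, and $0<\hat g(\xi)\lesssim(n^{-1/2}+|\xi|^2)^{-1}$. So $m_n^{(p)}$ is bounded pointwise by a constant times a finite sum of tree diagrams, with kernel $g*g$ on one edge $e_*$ and $g$ on the others. Such a diagram has Fourier transform $\hat g(\xi_{e_*})\prod_e\hat g(\xi_e)$, where $\xi_e$ is the sum of the frequencies of the leaves above $e$.

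By the Hausdorff–Young inequality, it suffices to show, for $f=\hat g^{\,\sigma}$ and normalised measure on the torus, that
$$\int f(\xi_{e_*})\prod_ef(\xi_e)\,d\xi_1\cdots d\xi_p\le\|f\|_{L^2}^{2p}.$$
For a planted binary tree $\mathsf t$, set $f_{\mathsf t}=f$ if $\mathsf t$ is a single edge. Set $f_{\mathsf t}=f\cdot(f_{\mathsf t_1}*f_{\mathsf t_2})$ if its root edge branches into $\mathsf t_1$ and $\mathsf t_2$. Since $\|f_1*f_2\|_\infty\le\|f_1\|_{L^2}\|f_2\|_{L^2}$, induction gives $\|f_{\mathsf t}\|_{L^2}\le\|f\|_{L^2}^{\#\text{edges}(\mathsf t)}$.

Cutting the shape at $e_*$ gives two planted trees $\mathsf t,\mathsf t'$, each with a copy of $e_*$, and with $2p$ edges in total. The integral equals $\int f_{\mathsf t}(\xi)f_{\mathsf t'}(-\xi)d\xi$, and Cauchy–Schwarz finishes the proof. ∎

For independent trees, $\mathbb E\langle D_j,D'_k\rangle^p=\langle m_j^{(p)},m_k^{(p)}\rangle$. A piece of size zero has $\ell=\delta_0$, whose moment functions have norm $1$. Taking $\sigma=2$ gives, for every $p$,
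$$\|\chi_n\|_p\le3\|\langle\ell^1,\ell^2\rangle\|_p\le C_p\begin{cases}n^{2-d/4},&4\le d\le7,\\ n^{1/4},&d\ge7.\end{cases}\tag{4.1}$$
By (3.1) and (1.1), it follows that
$$a_n=cn+O(n^{3/4})\quad(d\ge5),\qquad a_n=cn+O(n^{1/4})\quad(d\ge7).\tag{4.2}$$

## 5. The Gaussian regime

### Proof of Theorem 1(c)

Lemma 4(iii) and (4.1) give the expansion. It remains to show that $\kappa>0$.

Call a leaf (a childless vertex) *alone* if no other vertex has its position. Let $\mathcal A_n$ be the number of such leaves. We first show that $\mathbb E\mathcal A_n\gtrsim n$.

By (2.2), for $y\ne0$,
$$\mathbb E|\mathcal R_n\cap(\mathcal R_n+y)|\le2(n+1)\sum_hh\,p_h(y).$$
The last sum tends to $0$ as $y\to\infty$. So we can fix $y$ with $\mathbb E|(\mathcal R_n+y)\setminus\mathcal R_n|\ge cn/2$ for large $n$. Writing $y$ as a sum of steps gives
$$\sum_z\theta(z)\,\mathbb E|(\mathcal R_n+z)\setminus\mathcal R_n|\gtrsim n.$$
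A tree with $n+1$ edges and a marked leaf is a tree with $n$ edges and a marked contour time. Consecutive Catalan numbers have ratio at most $4$. Hence $4\,\mathbb E\mathcal A_{n+1}$ is at least the last sum, as required.

Now condition on the $\sigma$-field $\mathcal G$ generated by the tree and the positions of its non-leaf vertices. The steps $\xi_v$ to the leaves $v$ remain independent. Since $R_n=|V(T_n\setminus v)|+\mathbf 1_{v\text{ alone}}$, orthogonal projection on functions of one step gives
$$\operatorname{Var}(R_n\mid\mathcal G)\ge\sum_v\operatorname{Var}\big(\mathbb P(v\text{ alone}\mid\mathcal G,\xi_v)\,\big|\,\mathcal G\big).$$
Unless the tree has height one, which is exponentially unlikely, the parent of $v$ has a non-leaf neighbour. One value of $\xi_v$ puts $v$ on the position of that neighbour. So the $v$-th term is at least $\theta_{\min}\mathbb P(v\text{ alone}\mid\mathcal G)^2$, where $\theta_{\min}$ is the smallest atom of $\theta$. By Cauchy–Schwarz,
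$$\operatorname{Var}R_n\ge\theta_{\min}\frac{(\mathbb E\mathcal A_n-o(1))^2}{n}\gtrsim n.\qquad∎$$

### Proof of Theorem 1(d)

For $d=6$ we use part (b), which is proved independently in Section 8. Let $w_n=n$ for $d\ge7$ and $w_n=n\log(n+1)$ for $d=6$. Take $F=R$ in Section 3. Then $v_n/w_n$ has a positive limit, and $\|W_n\|_4=o(\sqrt{w_n})$ by Lemma 4(i) and (4.1).

Let $m=\max_{1\le k\le n}\|X_k\|_4/\sqrt{w_k}$. Expanding $\mathbb E(\sum_iX^i)^4$ shows that either the maximum is attained at $k=1$, or $m\le(\lambda_2m^4+C)^{1/4}+C$. Thus $\|X_n\|_4\lesssim\sqrt{w_n}$.

Iterate the decomposition $j$ times, with $j$ fixed. This gives $3^j$ pieces of sizes $n_i$. Up to $o(\sqrt{w_n})$ in $L^2$, $X_n$ is the sum of their centred ranges. Given the sizes, these are independent, with total variance $(1+o(1))v_n$ uniformly in the sizes.

By the Berry–Esseen inequality, the conditional Kolmogorov distance from the standardised sum to $\mathcal N(0,1)$ is at most $C\sum_i(n_i/n)^{3/2}$. The mean of this bound tends to $C(3/4)^j$. Let $n\to\infty$, then $j\to\infty$. ∎

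## 6. Localisation in dimensions 4, 5 and 6

In this section $d\in\{4,5,6\}$. Put
$$c_n=\begin{cases}8\pi^2\sqrt{\det\Gamma}/\log n,&d=4,\\ c,&d=5,6,\end{cases}\qquad\zeta_n=n^{1-d/8},\qquad b_n=c_n^2\zeta_n^2 .$$
We show that $\mathbf 1_{\mathcal R}$ can be replaced by $c_n\ell$ inside the cross terms.

### 6.1 A norm for cross terms

For a random function $f$ on $\mathbb Z^d$ with bounded $\ell^1$ norm, set
$$K_f(x,y)=\mathbb E[f(x)f(y)],\qquad[\![f]\!]=\|K_f\|_{\ell^2}^{1/2}.$$
This is the Schatten 4-norm of the operator $\psi\mapsto\langle\psi,f\rangle$ from $\ell^2$ to $L^2(\mathbb P)$. It is therefore a norm, and it is invariant under translation. For independent $f$ and $g$,
$$\|\langle f,g\rangle\|_2=\langle K_f,K_g\rangle^{1/2}\le[\![f]\!]\,[\![g]\!].\tag{6.1}$$

Lemma 5 with $\sigma=2$ and $\sigma=5/3$ gives
$$[\![\ell_n]\!]\le[\![D_n]\!]\lesssim\zeta_n,\qquad\|K_{D_n}\|_{\ell^{5/2}}\lesssim n^{2-3d/10}.\tag{6.2}$$
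Suppose $|K|$ is bounded by a constant times a sum of at most four translates of $K_{D_n}$. Then $\|K\|_{\ell^2}\le\|K\|_{\ell^1}^{1/6}\|K\|_{\ell^{5/2}}^{5/6}$ shows that
$$\|K\|_{\ell^1}\lesssim\eta n^2\quad\text{implies}\quad\|K\|_{\ell^2}\lesssim\eta^{1/6}\zeta_n^2.\tag{6.3}$$

### 6.2 Local structure decouples from position

The *$r$-view* from a vertex $v$ is the ball of radius $r$ about $v$ in the tree, together with the displacements $V_w-V_v$ on it. Let $\Pi_r$ be the law of the $r$-view from the end of the spine in the infinite tree. Let $\nu_n$ be the law of $V_o$ for a uniform vertex $o$ of $T_n$.

**Lemma 6.** (i) For $m\le n$ and $z\in\mathbb Z^d$,
$$\|\nu_n-\nu_m\|_{\ell^1}\le\frac{2(n-m)}{n+1},\qquad\|\nu_n-\nu_n(\cdot-z)\|_{\ell^1}\lesssim|z|(n+1)^{-1/4}.$$

(ii) Let $r\ge1$. There is a coupling under which, outside an event of probability $O(r^{1/2}(n+1)^{-1/4})$, the vertex $o$ has height at least $r$ and the pair ($r$-view from the root, $V_o$) equals a sample of $\Pi_r\otimes\nu_n$.

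*Proof.* (i) We have $\nu_n=\sum_h\pi_n(h)p_h$. Since $\rho_n(h)$ increases with $n$, (2.3) gives $\pi_n\ge\frac{m+1}{n+1}\pi_m$. This proves the first bound.

For the second, it suffices to take $z$ in the support of $\theta$. Consider the multiset of $h$ independent steps together with one extra step $z$. Its density with respect to the multiset of $h+1$ independent steps is the number of $z$-steps divided by $(h+1)\theta(z)$. Hence
$$\|p_{h+1}-p_h(\cdot-z)\|_{\ell^1}\lesssim(h+1)^{-1/2}.$$
The bound follows because (2.3) gives
$$\sum_h\pi_n(h)(h+1)^{-1/2}\lesssim(n+1)^{-1/4},\qquad\pi_n(0)+\sum_h|\pi_n(h+1)-\pi_n(h)|\lesssim(n+1)^{-1/2}.$$

(ii) If $o$ has height at least $r$, let $o_r$ be its ancestor at height $r$. Define the *stem* by deleting the strict descendants of $o_r$ and marking $o_r$. The spatial stem determines the $r$-view from the root.

A given stem with $j\le n$ edges has probability $4^{-j}u_{n-j}/u_n\ge4^{-j}$. The value $4^{-j}$ is the probability of the same stem in the infinite tree, where it consists of $r$ spine edges and $2r$ Galton–Watson trees. Given the spatial stem, $V_o-V_{o_r}$ has law $\nu_{n-j}$.

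By (i), the coupling can therefore be made to fail with probability at most a constant times
$$\mathbb E\min\Big(1,\frac j{n+1}\Big)+\frac{\mathbb E|V_{o_r}|}{(n+1)^{1/4}}\lesssim\frac r{(n+1)^{1/2}}+\frac{r^{1/2}}{(n+1)^{1/4}}.$$
Here the expectations refer to the infinite tree. We used that each Galton–Watson tree has at least $k$ edges with probability $O(k^{-1/2})$. The first term is the square of the second, and the claim follows. ∎

For a function $\omega$ of the $r$-view, let $\bar\omega=\Pi_r(\omega)$ and
$$f_\omega(x)=\sum_{v:V_v=x}\deg(v)\,\omega(v).$$

**Lemma 7.** Let $|\omega|\le1$ and $\eta=r^{1/2}n^{-1/4}$. Then
$$\|K_{f_\omega}-\bar\omega^2K_{D_n}\|_{\ell^1}\lesssim\eta n^2,\tag{6.4}$$
$$[\![f_\omega-\bar\omega D_n]\!]\lesssim\eta^{1/12}\zeta_n,\qquad\Big\|\sum_xf_\omega(x)-2n\bar\omega\Big\|_2\lesssim\eta^{1/2}n.\tag{6.5}$$
Moreover,
$$[\![\ell_n-\tfrac12D_n]\!]\lesssim n^{-1/48}\zeta_n,\qquad[\![\ell_n-\ell_n(\cdot-z)]\!]\lesssim(|z|n^{-1/4})^{1/12}\zeta_n.\tag{6.6}$$

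*Proof.* The kernel $K_{f_\omega}$ is a sum over pairs of corners. Up to symmetrisation and terms of total mass $O(n)$, these are the pairs $(s,t)$ of Lemma 3. Let $U_i$ be the displacement from the root of $T^i$ to $o$. The corners $s$ and $t$ have positions $U_1-U_2$ and $U_1-U_3$.

Apply Lemma 6(ii) to $T^2$ and $T^3$. When $o$ has height at least $r$ in a piece, the $r$-view from its root is the same in the piece as in $T_n$. By (2.5), outside an event of probability $O(\eta)$, the views at $s$ and $t$ thus equal two independent samples of $\Pi_r$ that are independent of the positions. This proves (6.4).

Apply (6.4) to $(\omega-\bar\omega)/2$. Then (6.3) gives the first bound in (6.5), and summing the kernel gives the second.

Taking $r=1$ and $\omega=1/\deg$ gives $f_\omega=\ell_n$, and comparing total masses shows that $\bar\omega=1/2$. This is the first bound in (6.6).

Finally, apply Lemma 6(i) to $U_2$, conditionally on the sizes and on $U_1,U_3$. This gives
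$$\|K_{D_n}-K_{D_n}(\cdot-z,\cdot)\|_{\ell^1}\lesssim|z|n^{-1/4}n^2.$$
The kernel of $D_n-D_n(\cdot-z)$ has at most twice this $\ell^1$ norm. Now (6.3) and the first bound in (6.6) give the second. ∎

### 6.3 Replacing the range by the occupation function

Below, $\delta_n=n^{-1/96}$ for $d=5,6$. For $d=4$, $\delta_n$ denotes a sequence tending to $0$, which we may enlarge finitely many times.

**Lemma 8.** We have
$$\max_{k\le n}[\![\mathbf 1_{\mathcal R_k}-c_n\ell_k]\!]\lesssim\delta_nc_n\zeta_n,\qquad\big\||\mathcal R^1\cap\mathcal R^2\cap\mathcal R^3|\big\|_2\lesssim\delta_nb_n .$$
The second bound holds for the decomposition of any $T_k$ with $k\le n$.

*Proof.* Use the local weight
$$\omega(v)=\Big(\sum_{w:\ \mathrm{dist}(v,w)<r,\ V_w=V_v}\deg w\Big)^{-1}.$$
Without the distance restriction, $f_\omega$ would equal $\mathbf 1_{\mathcal R_n}$. So $e=f_\omega-\mathbf 1_{\mathcal R_n}$ satisfies $0\le e\le f_\omega\le D_n$.

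*Dimensions 5 and 6.* Take $r=\lfloor n^{1/4}\rfloor$, so that $\eta\le n^{-1/8}$. By re-rooting and (2.3),
$$\mathbb E\sum_xe(x)\le2n\sum_{h\ge r}(2h+1)p_h(0)\lesssim n^{7/8}.$$
Thus $\|K_e\|_{\ell^1}\lesssim n^{2-1/8}$, and (6.3) gives $[\![e]\!]\lesssim n^{-1/96}\zeta_n$. By (6.5) and (4.2), $2\bar\omega=c+O(n^{-1/16})$. Now (6.5) and (6.6) give the first claim for $k=n$. It follows for $k\le n$ because $\delta_k\zeta_k$ is increasing.

*Dimension 4.* Take $r=\lfloor\sqrt n/\log^{100}n\rfloor$, so that $\eta\le\log^{-50}n$. We first prove that $2\bar\omega\sim c_n$. The lower bound follows from $e\ge0$, (6.5) and (1.1).

For the upper bound, pass $j$ times from a tree to its piece $T^1$, where $3^j\asymp\log^{204}n$. The result is a subtree containing the root. Given its size $m$, it is a copy of $T_m$.

Since $\mathbb Em=3^{-j}n$, its height is at least $r$ with probability $O(\mathbb E\sqrt m/r)=O(\log^{-2}n)$. By (2.5), $\mathbb E(m+1)^{-1/4}\le C^jn^{-1/4}$. So for fixed $\epsilon>0$, also $\mathbb P(m<n^{1-\epsilon})=O(\log^{-2}n)$.

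Outside these two events, $\omega(\text{root})\le1/D_m(0)$, where $D_m$ is computed in the subtree. Re-rooting and (6.5) give
$$\mathbb E[1/D_m(0)\mid m]=\frac{a_m}{2m},\qquad\mathbb E\,\omega(\text{root})=\bar\omega+O(\eta^{1/2}).$$
By (1.1), $2\bar\omega\le(1+o(1))c_n/(1-\epsilon)$. Hence $2\bar\omega\sim c_n$.

The $L^2$ convergence in (1.1), together with (6.5), now gives
$$\|K_e\|_{\ell^1}=\Big\|\sum_xf_\omega(x)-R_n\Big\|_2^2=o(c_n^2n^2).$$
Write $K_{f_\omega}=\bar\omega^2K_{D_n}+K'$. By (6.3) and (6.4), $\|K'\|_{\ell^2}\lesssim n\log^{-8}n$. Since $K_e\le K_{f_\omega}$,
$$K_e\le\min(K_e,\bar\omega^2K_{D_n})+|K'|.$$
Apply (6.3) to the minimum divided by $\bar\omega^2$. We get $[\![e]\!]=o(c_n\zeta_n)$. With (6.5) and (6.6), this proves the first claim for $k=n$. It extends to $n/\log^4n\le k\le n$ because $c_k\sim c_n$ there. For smaller $k$, (6.2) suffices.

*The triple intersection.* Let $K_k$ be the kernel of $\mathbf 1_{\mathcal R_k}$, so that $0\le K_k\le1$. By Hölder's inequality, the second moment of the triple intersection is at most
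$$8\max_{k\le n}\sum K_k^3\le8\max_{k\le n}\sum K_k^{5/2}.$$
For $d=5,6$, (6.2) bounds this by $Cn^{5-3d/4}\lesssim b_n^2n^{-1/4}$. For $d=4$, we have $K_n\le\bar\omega^2K_{D_n}+\min(1,|K'|)$, and so
$$\sum K_n^{5/2}\lesssim c_n^5n^2+\|K'\|_{\ell^2}^2\lesssim n^2/\log^5n=o(b_n^2).\qquad∎$$

**Proposition 9.** Let $0\le\varepsilon\le1$. Let $q$ be a symmetric probability on $\mathbb Z^d$ with $\sum_z q(z)|z|\lesssim\sqrt\varepsilon\,n^{1/4}$. For fixed $n$, consider the functional
$$F=R+\tfrac12c_n^2\langle\ell,q*\ell\rangle .$$
For all $k\le n$, its toll satisfies
$$\|\tau_k\|_2\lesssim\min\big(b_{k\vee2},\ (\delta_n+\varepsilon^{1/24})b_n\big).$$

*Proof.* The glued tree has occupation function $\sum_i\ell^i-2\delta_0$. By (2.6),
$$\tau_k=\sum_{i<j}\Big(c_n^2\langle\ell^i,q*\ell^j\rangle-\langle\mathbf 1_{\mathcal R^i},\mathbf 1_{\mathcal R^j}\rangle\Big)+|\mathcal R^1\cap\mathcal R^2\cap\mathcal R^3|-2c_n^2\sum_i\langle\delta_0,q*\ell^i\rangle+2c_n^2q(0).$$
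By (6.1), the last two terms are $O(c_n^2\zeta_{k\vee1})$ in $L^2$. By (6.1), (6.2) and Lemma 8 at size $k\vee2$, every term is $O(b_{k\vee2})$ in $L^2$.

For the second bound, write each bracket as
$$\langle c_n\ell^i-\mathbf 1_{\mathcal R^i},\mathbf 1_{\mathcal R^j}\rangle+\langle c_n\ell^i,c_n\ell^j-\mathbf 1_{\mathcal R^j}\rangle+c_n^2\langle\ell^i,q*\ell^j-\ell^j\rangle .$$
By (6.6) and Jensen's inequality, $\max_{m\le n}[\![q*\ell_m-\ell_m]\!]\lesssim\varepsilon^{1/24}\zeta_n$. Now (6.1) and Lemma 8 give the result. ∎

## 7. Dimensions 4 and 5: proof of Theorem 1(a)

### Convergence

Fix $\varepsilon\in(0,1]$. In Proposition 9, take $q(x)$ proportional to $\varphi_\varepsilon(n^{-1/4}\Gamma^{-1/2}x)$. Its normalising constant is asymptotic to $n^{d/4}\sqrt{\det\Gamma}$.

We have $b_k\lesssim(k/n)^{0.7}b_n$ for $2\le k\le n$, and $\min(y,x^{0.7})\le y^{1/7}x^{0.6}$. So Lemma 4(ii) with $a=0.6$ gives
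$$\sqrt{\operatorname{Var}F(T_n)}\lesssim(\delta_n+\varepsilon^{1/24})^{1/7}b_n+n^{0.6}.$$
Define $\gamma_n^\varepsilon$ like $\gamma^\varepsilon$, with $\mathcal I_n$ in place of $\mathcal I$. The last bound says that
$$\limsup_{n\to\infty}\Big\|\frac{R_n-a_n}{b_n}+\frac{\gamma_n^\varepsilon}{2\sqrt{\det\Gamma}}\Big\|_2\lesssim\varepsilon^{1/168}.\tag{7.1}$$

For fixed $\varepsilon,\varepsilon'$, the pair $(\gamma_n^\varepsilon,\gamma_n^{\varepsilon'})$ is bounded, and by (1.2) it converges in law to $(\gamma^\varepsilon,\gamma^{\varepsilon'})$. So (7.1) gives
$$\|\gamma^\varepsilon-\gamma^{\varepsilon'}\|_2\lesssim\varepsilon^{1/168}+\varepsilon'^{\,1/168},$$
and $\gamma_d$ exists. By (7.1) again,
$$\frac{R_n-a_n}{b_n}\Longrightarrow-\frac{\gamma_d}{2\sqrt{\det\Gamma}},$$
with convergence of variances. Substituting the value of $b_n$ gives the stated constants.

### The limit is neither constant nor Gaussian

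Constants in this part do not depend on $p$. Let $I_n=\langle\ell^1,\ell^2\rangle/\zeta_n^2$. Proposition 9 with $q=\delta_0$ gives $I_n\le\chi_n/b_n+o_{\mathbb P}(1)$. Lemma 4(i) for $F=R$ gives
$$\chi_n\le|X_n|+\sum_i|X^i|+Cb_n.$$
Each $X^i/b_{N_i\vee2}$ has the same limit law as $X_n/b_n$. By (4.1), $I_n$ is bounded in every $L^p$. Passing to subsequential limits in law, we obtain
$$\limsup_n\|I_n\|_p\le C(1+\|\gamma_d\|_p).\tag{7.2}$$

We now bound the left side from below, for $p\geq2$ a power of $2$. Let $\bar m$ be the $p$-point moment function of $\ell_k$ seen from a uniform vertex, averaged over $k\in[n/4,n/3]$. By (2.4) and Cauchy–Schwarz, for any finite $\mathbb B\subset\mathbb Z^d$,
$$\mathbb E\langle\ell^1,\ell^2\rangle^p\gtrsim\|\bar m\|_{\ell^2}^2\ge|\mathbb B|^{-p}\Big(\sum_{\mathbb B^p}\bar m\Big)^2 .$$

Take the complete binary tree with $p$ leaves, planted at an extra leaf $v_0$. Give each of its $2p-1$ edges an integer length in $[\sqrt{n/p},2\sqrt{n/p}]$. For large $n$, (2.2) shows that each resulting tree has on average at least $e^{-Cp}n^{3/2}$ embeddings in $T_k$. Summing over the lengths and over the $p!$ orderings of the leaves gives on average at least $e^{-Cp}n^{p+1}$ distinct tuples $(v_0,\dots,v_p)$.

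For each tuple, with probability at least $2^{-2p}$, all $2p-1$ segments have displacement at most $C(n/p)^{1/4}$. Then every $V_{v_i}-V_{v_0}$ lies in the ball $\mathbb B$ of radius $C(n/p)^{1/4}\log p$. Hence $\sum_{\mathbb B^p}\bar m\ge e^{-Cp}n^p$, and
$$\liminf_n\|I_n\|_p\gtrsim p^{d/4}(\log p)^{-d}.$$
A constant or Gaussian variable has $L^p$ norms $O(\sqrt p)$. So (7.2) rules out both. ∎

## 8. Dimension 6: proof of Theorem 1(b)

Let $J_n=\langle\ell_n,\ell_n\rangle$ and $A=(2\pi)^{-3}(\det\Gamma)^{-1/2}$. Proposition 9 with $q=\delta_0$ and $\varepsilon=0$ shows that $R+\frac12c^2J$ has toll $O(n^{1/2-1/96})$ in $L^2$. By Lemma 4(iii), its variance is $O(n)$. It therefore suffices to prove
$$\operatorname{Var}J_n\sim8A^2n\log n.\tag{8.1}$$
We use $\operatorname{Var}J_n=\operatorname{Var}\mathbb E[J_n\mid T_n]+\mathbb E\operatorname{Var}(J_n\mid T_n)$, and write $\rho=\rho_n$.

### Pairs of paths

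The variable $J_n-(n+1)$ counts oriented paths of positive length whose endpoints have the same position. Two oriented paths of lengths $k,l\ge1$ span a marked plane tree of one of three kinds.

1. **The paths are disjoint.** For each length of the connecting path there are $4kl$ configurations, one for each choice of a corner on each path.

2. **They share exactly one vertex.** There are $6$, $2$ or $1$ cyclic orders, according to whether that vertex is interior to both paths, one, or neither. This gives $6kl-2k-2l+2$ configurations.

3. **They share $h\ge1$ edges.** Put $i=k-h$ and $j=l-h$. There are two relative orientations. The extra edges are distributed between the two ends of the shared segment, with a factor $2$ at each end where both paths continue. The total is
$$\mathsf M(i,j)=8ij+4\quad(ij>0),\qquad\mathsf M(i,j)=2(i+j+1)\quad(ij=0).$$

### Fluctuations due to the tree

Let $P_k$ be the number of oriented paths of length $k$. Then $\mathbb E[J_n\mid T_n]=n+1+\sum_kp_k(0)P_k$. Use (2.2) and the telescoping identity $\sum_{H>m}2H\rho(H)=(n-m)\rho(m)$. For $k\le l$,
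$$\begin{aligned}\frac{\operatorname{Cov}(P_k,P_l)}{n+1}={}&4kl(n+1)\big[\rho(k+l)-\rho(k)\rho(l)\big]\\&+\big[2(k+l)(6kl-2k-2l+2)-4kl(k+l+1)\big]\rho(k+l)\\&+\sum_{i=0}^{k-1}2(l+i)\,\mathsf M(i,l-k+i)\,\rho(l+i).\end{aligned}$$

Terms with $l>n^{2/3}$ are negligible. For $l\le n^{2/3}$, the product formula for $\rho$ gives
$$\frac{\rho(k+l)}{\rho(k)\rho(l)}=1-\frac{2kl}n+O\Big(\frac{k^2l^2}{n^2}\Big).$$
It also gives $\rho(k)=1+O(k^2/n)$, and $\rho(l+i)/\rho(l)=1+O(kl/n)$ for $i\le k$. After division by $\rho(l)$, and up to errors $O(k^2l+k^3l^3/n)$, the three lines above are respectively
$$-8k^2l^2,\qquad8kl^2-4l^2,\qquad8k^2l^2-8kl^2+4l^2+\tfrac83k^3l-\tfrac43k^4 .$$
Therefore
$$\operatorname{Cov}(P_k,P_l)=(n+1)\rho(l)\Big[\tfrac83k^3l-\tfrac43k^4+O\big(k^2l+k^3l^3/n\big)\Big].$$

Multiply by $p_k(0)p_l(0)$ and sum. The error terms and the diagonal contribute $O(n)$. We have $p_k(0)\sim Ak^{-3}$, after averaging over parity in the bipartite case, and $\sum_l\rho(l)/l\sim\frac12\log n$. Hence
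$$\operatorname{Var}\mathbb E[J_n\mid T_n]\sim2nA^2\Big(\frac83-\frac23\Big)\sum_l\frac{\rho(l)}l\sim2A^2n\log n.\tag{8.2}$$

### Fluctuations due to the steps

Given the tree, only paths sharing an edge are correlated. Let $S$ be a $\theta$-walk, and put
$$Q(h,i,j)=\sum_xp_h(x)p_i(x)p_j(x)-p_{h+i}(0)p_{h+j}(0)=\operatorname{Cov}\big(p_i(S_h),p_j(S_h)\big).$$
By (2.2),
$$\mathbb E\operatorname{Var}(J_n\mid T_n)=2(n+1)\sum_HH\rho(H)\sum_{\substack{h+i+j=H\\h\ge1}}\mathsf M(i,j)Q(h,i,j).$$

We first dominate the inner summand. By symmetry suppose $i\le j$. If $h\ge j$, then $|Q|\lesssim H^{-3}(i+j+1)^{-3}$.

If $j>h$, write $Q=\mathbb E\big[p_i(S_h)(p_j(S_h)-p_j(S_h'))\big]$, with $S'$ an independent copy of $S$. The local limit theorem gives $|p_j(S_h)-p_j(S'_h)|\lesssim j^{-7/2}|S_h-S'_h|$. So $|Q|\lesssim H^{-7/2}(h+i)^{-5/2}$. In all cases,
$$H^4\,\mathsf M\,|Q|\lesssim\frac H{i+j+1}+\Big(\frac H{h+i}\Big)^{3/2}+\Big(\frac H{h+j}\Big)^{3/2}.$$

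These singularities are integrable at the corners of the two-dimensional simplex. By the local limit theorem and dominated convergence, $H^2$ times the inner sum converges to $8A^2\mathsf K$, where
$$\mathsf K=\int_{\substack{h+i+j=1\\h,i,j>0}}ij\Big[(hi+hj+ij)^{-3}-(h+i)^{-3}(h+j)^{-3}\Big]di\,dj .$$
In the bipartite case, $Q$ vanishes unless $h\equiv i\equiv j\pmod 2$, and is asymptotically four times larger on these triples. So the limit is the same.

Substitute $x=h/(h+i)$ and $y=h/(h+j)$, and put $z_m=\int_0^1(1-x)x^mdx=\frac1{(m+1)(m+2)}$. Then
$$\begin{aligned}\mathsf K&=\int_0^1\!\!\int_0^1(1-x)(1-y)(x+y-xy)\frac{(1-xy)^{-3}-1}{xy}\,dx\,dy\\&=\sum_{m\ge1}\binom{m+2}2(2z_mz_{m-1}-z_m^2)=\frac12\sum_{m\ge1}(2z_{m-1}-z_m)=\frac34 .\end{aligned}$$
Thus $\mathbb E\operatorname{Var}(J_n\mid T_n)\sim6A^2n\log n$. Adding (8.2) proves (8.1) and completes the proof of Theorem 1. ∎

## 9. The infinite tree: proof of Theorem 2

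Let $d\ge7$. Call an event *negligible* if its probability is $O(n^{-a})$ for every $a$. Put
$$M_n=-\min_{0\le j\le n}\mathsf C_j,\qquad L_n=\mathsf C_n+2M_n,\qquad r=n^{0.26}.$$
Apply Hoeffding's inequality to the contour and then to the steps. Outside a negligible event, $L_n\le n^{0.51}$ and $\operatorname{diam}V[0,n]\le r$.

### Step 1: reduction to independent trees

Cut the contour at its $M_n$ first-passage down-steps and at the last-passage up-steps that follow its minimum. This shows that the part explored during $[0,n]$ is a path $0,1,\dots,L_n$ carrying trees $T_0^+,\dots,T^+_{L_n}$. Their sizes $k_i$ sum to $(n-L_n)/2$. The past consists of independent trees $T_i^-$ attached at the vertices $i<M_n$, and an independent infinite tree attached at the vertex $M_n$.

Each admissible choice of $(M_n,L_n)=(m,l)$ and of the forest $(T_i^+)$ has probability $2^{-n}$. This is twice the probability of that forest for $l+1$ independent Galton–Watson trees. By a union bound over $(m,l)$, an event is therefore negligible if it is negligible for independent trees, uniformly in $m\le l\le n^{0.51}$. Steps 2 and 3 take place in this independent model.

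### Step 2: cross terms

By Lemma 6(ii), the infinite tree is the local limit of $T_n$. By Lemma 5 and Fatou's lemma, its $p$-point moment function lies in $\ell^{\sigma'}$ whenever $1<\sigma<\min(2,d/4)$.

Restrict this function to $\mathbb B^p$, where $\mathbb B$ is a ball of radius $O(r)$. By Hölder's inequality, its $\ell^2$ norm is $O(r^{dp(1/\sigma-1/2)})$. As $\sigma\uparrow\min(2,d/4)$, the exponent $d(2/\sigma-1)$ tends to $(8-d)_+\le1$.

So if $A,A'$ are the ranges of independent infinite trees rooted at the same vertex or at adjacent vertices, then for every $p$,
$$\big\||A\cap A'\cap\mathbb B|\big\|_p\le C_pn^{0.27}.\tag{9.1}$$
The same bound holds for subtrees of these trees.

### Step 3: overlaps grow linearly along the path

For an interval $I$, let $A_I^\pm$ be the union of the ranges of the $T_i^\pm$, $i\in I$, and let $A_I=A_I^+\cup A_I^-$. Define
$$\Phi(I)=\sum_{i\in I}|A_i^+|-|A_I^+|,\qquad\Psi(I)=|A_I^+\cap A_I^-| .$$
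Let $\Xi$ be $\Phi$ or $\Psi$. For adjacent intervals $I,J$, the defect $\Xi(I\cup J)-\Xi(I)-\Xi(J)$ is a sum over sites. The contribution of each site is bounded in absolute value by the indicator of $A_I\cap A_J\cap A^+_{I\cup J}$.

Every generation of a critical tree has mean size one. So for $|I|=|J|=k$,
$$\mathbb E|A_I\cap A_J|\lesssim\sum_{i,j<k}\ \sum_{h,h'\ge0}(1+i+j+h+h')^{-7/2}\lesssim\sqrt k.\tag{9.2}$$

Truncate each defect to the sites within distance $r$ of the position of the first vertex of $J$. For a dyadic interval $I$, let $\Delta_I$ be the truncated defect between its halves. For a singleton, let $\Delta_I$ be $\Xi(I)$, truncated in the same way.

On the event $\operatorname{diam}A^+_{[0,l]}\le r$, the truncation changes nothing. On this event, for $h\le l+1$, $\Xi([0,h))$ equals the sum of $\Delta_I$ over dyadic $I\subset[0,h)$, plus $O(\log n)$ further truncated defects.

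For each dyadic length $k$, the $\lfloor h/k\rfloor$ variables $\Delta_I$ are independent and identically distributed. By (9.1) and (9.2),
$$\|\Delta_I\|_p\le C_pn^{0.27},\qquad\mathbb E\Delta_I^2\le n^{0.28}\,\mathbb E|\Delta_I|+O(1)\lesssim n^{0.28}\sqrt k .$$
Apply Rosenthal's inequality and sum over $k$. The centred total, together with the further defects, is $O(n^{0.4})$ in every $L^p$.

By (9.2), the means sum to $h\sum_{k\text{ dyadic}}k^{-1}\mathbb E\Delta_{[0,k)}+O(\sqrt h)$. By dominated convergence, as $n\to\infty$ this series tends to
$$\alpha_\Xi=\lim_{j\to\infty}2^{-j}\,\mathbb E\,\Xi([0,2^j)).$$
We have $\alpha_\Psi>0$, because $A^+_I\cap A_I^-$ contains the range of the path, which is a transient random walk.

Similarly, by (4.2), the variables $(a_{k_i}-ck_i)\mathbf 1_{k_i\le n}$ are $O(n^{1/4})$ and have second moment $O(\log n)$. Their mean converges to some $\alpha_0$. Rosenthal's inequality applies to their sum as well.

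By Markov's inequality, deviations larger than $n^{0.45}$ in any of these sums are negligible. We transfer this to the original model using Step 1. There all the quantities are deterministically $O(n)$, and $\|L_n\|_2\lesssim\sqrt n$. Hence, with errors $o(\sqrt n)$ in $L^2$,
$$\Phi([0,L_n])\approx\alpha_\Phi L_n,\qquad\Psi([0,M_n))\approx\alpha_\Psi M_n,\qquad\sum_{i\le L_n}(a_{k_i}-ck_i)\approx\alpha_0L_n .$$

### Step 4: conclusion

We have $\widetilde R_n=\sum_i|A_i^+|-\Phi([0,L_n])$ and $\widetilde R_n-Y_n=|V[0,n]\cap V(-\infty,0]|$. The latter differs from $\Psi([0,M_n))$ by at most the pairwise intersections of the three arms meeting at the vertex $M_n$, restricted to $V[0,n]$. By (9.1) and Step 1, these are $O(n^{0.28})$ outside a negligible event.

Set $\beta=\alpha_0-\alpha_\Phi-c/2$ and $Z_n=\sum_i(|A_i^+|-a_{k_i})$. With errors $o(\sqrt n)$ in $L^2$,
$$\widetilde R_n\approx\frac{cn}2+Z_n+\beta L_n,\qquad Y_n\approx\frac{cn}2+Z_n+\beta L_n-\alpha_\Psi M_n .$$
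By stationarity, $\mathbb EY_n=n\,\mathbb EY_1$ exactly. Also $\mathbb EZ_n=0$ and $\mathbb EL_n=2\mathbb EM_n\asymp\sqrt n$. Taking expectations therefore forces $2\beta=\alpha_\Psi>0$. In particular,
$$Y_n\approx\frac{cn}2+Z_n+\beta\,\mathsf C_n .$$

Given $M_n$, $L_n$ and $(k_i)$, the variable $Z_n$ is a sum of independent copies of $R_{k_i}-a_{k_i}$. By Theorem 1(c) and (d), $R_k-a_k$ can be coupled with an $\mathcal N(0,\kappa k)$ variable with mean squared error at most $\epsilon k+C_\epsilon$, for every $\epsilon>0$.

Using these couplings independently, we obtain a standard Gaussian variable $Z$, independent of $(M_n,L_n)$, such that
$$\big\|Z_n-\sqrt{\kappa(n-L_n)/2}\;Z\big\|_2^2\le\epsilon n+C_\epsilon\,\mathbb E(L_n+1).$$
Finally, $(\mathsf C_n,L_n)/\sqrt n$ converges in law, with all moments, to $(B_1,B_1-2\min_{[0,1]}B)$. This proves Theorem 2. ∎

## References

1. D. Aldous, Tree-based models for random distribution of mass, *J. Stat. Phys.* 73 (1993).
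2. D. Aldous, Recursive self-similarity for random trees, random triangulations and Brownian excursion, *Ann. Probab.* 22 (1994).
3. A. Asselah, B. Schapira and P. Sousi, Capacity of the range of random walk on $\mathbb Z^4$, *Ann. Probab.* 47 (2019).
4. T. Bai and Y. Hu, A central limit theorem for the range of random walk indexed by an infinite tree, arXiv:2511.17101.
5. N. C. Jain and W. E. Pruitt, The range of transient random walk, *J. Analyse Math.* 24 (1971).
6. S. Janson and J.-F. Marckert, Convergence of discrete snakes, *J. Theoret. Probab.* 18 (2005).
7. G. F. Lawler and V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
8. J.-F. Le Gall, Propriétés d'intersection des marches aléatoires I, *Comm. Math. Phys.* 104 (1986).
9. J.-F. Le Gall and S. Lin, The range of tree-indexed random walk, *J. Inst. Math. Jussieu* 15 (2016).
10. J.-F. Le Gall and S. Lin, The range of tree-indexed random walk in low dimensions, *Ann. Probab.* 43 (2015).
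11. J. Rosen, Renormalization and limit theorems for self-intersections of superprocesses, *Ann. Probab.* 20 (1992).
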